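# The acyclic edge colouring conjecture holds asymptotically

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fiamčík, and independently Alon, Sudakov and Zaks, conjectured that every graph of maximum degree Δ has a proper edge colouring with Δ+2 colours and no two-coloured cycle. The best established bound for general graphs is about 3.142Δ. We prove that Δ+O(Δ/log Δ) colours suffice. The result holds for list colouring, and the colouring can be found in expected polynomial time. The proof applies the witness method of Moser and Tardos to a semi-random colouring process.

## 1. Introduction

Graphs are finite and simple. A proper edge colouring is *acyclic* if no cycle receives only two colours. The least number of colours in such a colouring of $G$ is denoted $a'(G)$. Clearly $a'(G)\ge\Delta(G)$. Fiamčík [7] and Alon, Sudakov and Zaks [2] conjectured that $a'(G)\le\Delta(G)+2$.

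### Previous results

The following bounds hold for all graphs of maximum degree Δ, up to rounding.

| Bound | Authors |
|---|---|
| $64\Delta$ | Alon, McDiarmid, Reed [1] |
| $16\Delta$ | Molloy, Reed [13] |
| $9.62(\Delta-1)$ | Ndreca, Procacci, Scoppola [16] |
| $4(\Delta-1)$ | Esperet, Parreau [5] |
| $3.74(\Delta-1)+1$ | Giotis, Kirousis, Psaromiligkos, Thilikos [8] |
| $3.569(\Delta-1)$ | Fialho, de Lima, Procacci [6] |
| $3.142(\Delta-1)+1$ | Kirousis, Livieratos, Singh (2026) [11] |

Better bounds are known under girth assumptions. The conjecture holds for girth at least $C\Delta\log\Delta$ [2]. Cai, Perarnau, Reed and Watts [3] proved that $a'(G)\le(1+\varepsilon)\Delta$ when both Δ and the girth are large in terms of $\varepsilon$.

Two preprints announced stronger general bounds: $(1+\varepsilon)\Delta$ in arXiv:0803.1455, and less than $2\Delta$ in arXiv:1901.07856. The later literature treats neither as established: [3] presents the large-girth case as new, and [11] names [6] as the previous record. We have not verified these preprints and use nothing from them.

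### The new result

**Theorem 1.** *There is $\Delta_0$ such that the following holds for all $\Delta\ge\Delta_0$. Let $G$ have maximum degree at most Δ, and give each edge a list of at least*
$$\Delta+\frac{1500\,\Delta}{\ln\Delta}$$
*colours. Then $G$ has a proper edge colouring from these lists in which the union of any two colour classes is a disjoint union of paths, each with at most $25\ln^2\Delta$ edges. A randomized algorithm finds such a colouring in an expected polynomial number of arithmetic operations.*

In particular, $a'(G)=(1+o(1))\Delta(G)$ for all graphs. This settles the asymptotic form of the conjecture and removes the girth hypothesis from [3]. The exact bound $\Delta+2$ remains open. We have not optimized the constants.

For colourings with such short two-coloured paths, the error term is optimal up to a factor $O(\log\Delta)$. Indeed, in a $q$-colouring of a Δ-regular graph on $n$ vertices, the two largest classes together have at least $n\Delta/q$ edges. If they form paths with at most $k$ edges each, then $n\Delta/q\le nk/(k+1)$, so $q\ge\Delta+\Delta/k$.

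### Method

Moser and Tardos [15] draw all random choices from a fixed table and explain an unwanted outcome by a *witness*. They bound the probability of each witness by a product of weights, and sum these products by generating witnesses step by step. Earlier applications to our problem recolour one edge at a time, and this approach breaks down below $2\Delta-1$ colours, as noted in [3].

We prove a witness lemma for a process that colours the graph gradually. In it, each coloured edge has weight at most $1/((1+\varepsilon)\Delta)$. A path can be continued in at most Δ ways, so the generation of two-coloured paths is subcritical. This controls cycles of all lengths at once. The process then fails near a given edge so rarely that we can resample its table until it fails nowhere.

The process is a nibble with equalizing coins, as in Kahn [10], Molloy and Reed [14] and [3]. Treating cycles as conflicts is in the spirit of [4, 9]. Kwan, Sah, Sawhney and Simkin [12] also combine product bounds for a greedy process with high moments.

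We use two external results. The first is the following.

**Theorem 2 (Moser–Tardos [15]).** *Let $\mathcal B$ be a finite family of events determined by finitely many independent variables. Write $B\sim B'$ if $B\ne B'$ and they depend on a common variable. Suppose that $\lambda:\mathcal B\to(0,1)$ satisfies*
$$\Pr[B]\le\lambda(B)\prod_{B'\sim B}(1-\lambda(B'))\qquad\text{for all }B\in\mathcal B.$$
*Then repeatedly resampling the variables of an event that holds reaches an outcome avoiding all of $\mathcal B$. The expected number of resamplings is at most $\sum_B\lambda(B)/(1-\lambda(B))$.*

The second is Bernstein's inequality. If $U$ is a sum of independent variables with values in $[0,b]$, then for $t>0$,
$$\Pr[U\ge \mathbb EU+t]\le\exp\Big(-\frac{t^2}{2b(\mathbb EU+t)}\Big).\tag{1}$$

We also use a consequence of Markov's inequality, obtained by counting ordered $m$-tuples. Suppose that $X$ counts how many of at most $n$ events hold, and that any $m$ of them hold together with probability at most $\pi^m$. Then for $t>m$,
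$$\Pr[X>t]\le\Big(\frac{n\pi}{t-m}\Big)^m.\tag{2}$$

## 2. Parameters

Throughout, Δ is sufficiently large and implicit constants are absolute. Put
$$K=\Delta^{1/20},\qquad \varepsilon=\frac{25}{\ln K}=\frac{500}{\ln\Delta},\qquad q=\lceil(1+3\varepsilon)\Delta\rceil,$$
$$\gamma=K^{-2},\quad \eta=\varepsilon^3,\quad \beta=1-\varepsilon,\quad L=\lceil\ln^2\Delta\rceil,\quad m=\lceil K^6\rceil,\quad M=K^7.$$
We may assume that every list has exactly $q$ colours. Note that $1/\varepsilon$, $1/\eta$ and $L$ are all $K^{o(1)}$.

Let $p_i=(1-\beta\gamma)^i$, and let $T$ be least with $p_T\le K^{-3}$. Then $T=O(K^2\ln\Delta)$ and $p_T\ge K^{-3}/2$. For $0\le i\le T$ define
$$h_i=\frac{p_i}{p_i+\varepsilon},\qquad \theta_i=\frac{20p_i}{(p_i+\varepsilon)^2},\qquad \kappa_i=\gamma(2h_i+\theta_i),\qquad s_i=\frac{1-p_i}{(1+\varepsilon)\Delta}.$$
Finally, set $\ell_0=q$, $a_0=1$ and
$$\ell_{i+1}=\lceil\ell_i\exp(-\kappa_i-\eta\gamma)\rceil,\qquad a_{i+1}=a_i\exp(-\kappa_i-\gamma+\eta\gamma),\qquad r_i=\gamma/\ell_i.$$

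After $i$ rounds, lists will have size $\ell_i$. The probability that a given edge has a given colour will be at most $s_i$. The probability that it is uncoloured and still has that colour available will be at most $a_i$.

**Lemma 3.** *The following hold whenever the indices lie in $\{0,\dots,T\}$.*

* **(N1)** $\kappa_i\le6\gamma/\varepsilon$ and $K^{19}\le\ell_i\le q\le2\Delta$. Also $h_i\ell_i$ and $\theta_i\ell_i$ are at least $K^{16}/4$.
* **(N2)** $(\kappa_i+\eta\gamma/2)\ell_i\le\ell_i-\ell_{i+1}\le7\gamma\ell_i/\varepsilon$.
* **(N3)** $qa_i\le p_i\ell_i$ and $a_ir_i\le s_{i+1}-s_i\le\gamma/((1+\varepsilon)\Delta)$.
* **(N4)** $h_{i+1}\ell_{i+1}\ge h_i\ell_i\,(a_{i+1}/a_i)\exp(\gamma h_i+\eta\gamma)$.

*Proof.* We have $h_i\le1$ and $\theta_i\le5/\varepsilon$, which gives the bound on $\kappa_i$. Since $p_i-p_{i+1}=\beta\gamma p_i$,
$$\kappa_i\le\frac{23\gamma p_i}{(p_i+\varepsilon)^2}\le\frac{23}{\beta}\Big(\frac1{p_{i+1}+\varepsilon}-\frac1{p_i+\varepsilon}\Big).$$
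Thus $\sum_{i<T}\kappa_i\le24/\varepsilon$. As $\eta\gamma T=o(1)$, we get $\ell_i\ge\Delta\exp(-25/\varepsilon)=K^{19}$. Also $h_i,\theta_i\ge p_T/2$. This proves (N1).

For (N2), write $\ell_i-\ell_{i+1}=(\kappa_i+\eta\gamma+O(\gamma^2/\varepsilon^2))\ell_i+O(1)$. Both error terms are $o(\eta\gamma\ell_i)$.

In each step, $a_i/\ell_i$ is multiplied by at most $\exp(-\gamma+2\eta\gamma)\le1-\beta\gamma$. Hence $a_i/\ell_i\le p_i/q$. Since $\beta q\ge(1+\varepsilon)\Delta$,
$$a_ir_i\le\frac{\beta\gamma p_i}{(1+\varepsilon)\Delta}=s_{i+1}-s_i,$$
which proves (N3).

Finally, $1-h_i\ge\varepsilon/2$, so
$$\frac{h_{i+1}}{h_i}=\frac{1-\beta\gamma}{1-\beta\gamma h_i}=\exp\big(-\beta\gamma(1-h_i)+O(\gamma^2)\big)\ge\exp\big(-\gamma(1-h_i)+3\eta\gamma\big).$$
Multiplying by $\ell_{i+1}/\ell_i\ge\exp(-\kappa_i-\eta\gamma)$ gives (N4). ∎

## 3. The process

### States

A *pair* is $x=(e,c)$, where $e=uv$ is an edge and $c$ is in its list. It lies *on* $e$ and occupies the two *slots* $(u,c)$ and $(v,c)$. A set of pairs is *proper* if no two lie on the same edge or share a slot. An *alternating* path or cycle is a proper set of pairs that uses at most two colours and whose edges form a path or cycle.

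A pair $x$ is *blocked* by a set $\psi$ if $x$, together with some pairs of $\psi$ on other edges, forms either

* an alternating cycle with at most $L$ edges, or
* an alternating path with exactly $L$ edges whose first pair is $x$.

If $x$ and pairs of $\psi$ form an alternating cycle of any length, or an alternating path with $2L$ edges, then $x$ is blocked by $\psi$.

A *state* $(\phi,A)$ consists of a partial colouring $\phi$ and a set $A$ of *available* pairs such that:

* $\phi$ is a proper set of pairs with no alternating cycle and no alternating path with $2L$ edges;
* each $x\in A$ lies on an uncoloured edge, $\phi\cup\{x\}$ is proper, and $x$ is not blocked by $\phi$.

Write $A(e)$ for the set of available pairs on $e$, and call $e$ *live* if $A(e)\neq\emptyset$.

Distinct $x,y\in A$ are *rivals* if $\phi\cup\{x,y\}$ contains an alternating cycle through both. Let $R(x)$ be the set of rivals of $x$. Let $N(x)$ consist of $R(x)$ and the other available pairs that share a slot with $x$. The relation $y\in N(x)$ is symmetric, and $N(x)$ has no pair on the edge of $x$.

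Let $x=(uv,c)$. For each $y\in R(x)$, fix such a cycle, and call its colour $d\ne c$ the *second colour* of $y$ with respect to $x$. Deleting $x$ and $y$ from the cycle leaves two disjoint paths of $\phi$, which we call the *arms*. They start at $u$ and $v$, are coloured $d,c,d,\dots$, and each has fewer than $2L$ edges. One of them may be a single vertex.

**Lemma 4.** *Distinct rivals of $x$ have distinct second colours.*

*Proof.* At each vertex of an arm, both the $c$-slot and the $d$-slot are occupied by pairs of the cycle. Since $\phi\cup\{x\}$ and $\phi\cup\{y\}$ are proper, the arms are the components of $u$ and $v$ in the subgraph that $\phi$ colours with $c$ and $d$. So $d$ determines the arms. Their far ends determine the edge of $y$, and their parity determines its colour. ∎

An available pair $x$ on $e$ is *$i$-regular* if:

* **(R1)** each slot of $x$ is occupied by at most $h_i\ell_i$ available pairs;
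* **(R2)** for every vertex $w\notin e$, at most $M$ rivals of $x$ lie on edges containing $w$;
* **(R3)** $|R(x)\cap R(x')|\le M$ for every available $x'$ not on $e$;
* **(R4)** $|R(x)|\le\theta_i\ell_i$.

Removing other pairs from $A$ preserves regularity.

Suppose that all available pairs are $i$-regular. Then $r_i|N(x)|\le\kappa_i$. Every edge and every slot carries at most $M$ rivals of $x$. This follows from Lemma 4 for slots at the ends of $e$, and from (R2) otherwise. Consequently:

* **(O1)** Every edge carries at most $M+1$ pairs of $N(x)$.
* **(O2)** If $x,x'\in A$ lie on different edges, then at most $6M$ pairs of $N(x)\cap N(x')$ do not occupy a slot common to $x$ and $x'$.

To check (O2), note that there are at most $M$ common rivals. At most $4M$ pairs are rivals of one of $x,x'$ and share a slot with the other. At most four pairs occupy one slot of $x$ and a different slot of $x'$.

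### One round

Fix linear orders on the edges and on the colours. Start with $\phi_0=\emptyset$, and let $A_0=A_0^*$ be the set of all pairs. All pairs are $0$-regular, since $h_0\ell_0\ge\Delta$ and there are no rivals.

For $0\le i<T$, round $i$ starts from a state $(\phi_i,A_i)$ in which all available pairs are $i$-regular and every live edge has exactly $\ell_i$ available pairs. The sets $N(x)$ below refer to this state.

1. **Fire.** Independently, each live edge *fires* at most one of its available pairs, each with probability $r_i$. It fires nothing with probability $1-\gamma$. Let $F_i$ be the set of fired pairs. A fired pair is *clean* if it shares no slot with a pair fired on an earlier edge. Let $\psi_i$ consist of $\phi_i$ and the clean pairs. This set is proper.

2. **Accept.** A pair of $A_i(e)$ is *spoiled* if it shares a slot with a pair fired on an earlier edge, or is blocked by $\phi_i$ together with the clean pairs on earlier edges. Obtain $\phi_{i+1}\subseteq\psi_i$ by adding to $\phi_i$ all fired pairs that are not spoiled.

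3. **Delete.** Each $x\in A_i$ tosses an independent coin, which shows heads with probability $\kappa_i-r_i|N(x)|$. Delete $x$ if its edge is now coloured, or $N(x)\cap F_i\neq\emptyset$, or $x$ is blocked by $\psi_i$, or its coin shows heads. In particular, every spoiled pair is deleted.

4. **Trim.** Each edge that was live and is still uncoloured keeps its first $\ell_{i+1}$ remaining pairs. If fewer remain, the edge *fails* and loses all its pairs. Call the resulting set $A^*_{i+1}$.

5. **Regularize.** Each edge carrying a pair that is not $(i+1)$-regular in $(\phi_{i+1},A^*_{i+1})$ *fails* and loses all its pairs. Call the resulting set $A_{i+1}$.

If $\phi_{i+1}$ contained an alternating cycle, or an alternating path with $2L$ edges, then its last newly accepted pair in the edge order would have been spoiled. Together with Step 3, this shows that $(\phi_{i+1},A^*_{i+1})$ is a state. Steps 4 and 5 restore the other assumptions. So the process is always defined, whether or not edges fail, and $A^*_{i+1}\subseteq A_i\subseteq A_i^*$.

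All randomness comes from a table of independent uniform variables in $[0,1]$. The *column* of an edge $e$ holds, for each round, one variable for the firing of $e$ and one for the coin of each pair on $e$.

## 4. The witness lemma

**Lemma 5.** *Condition on any history before round $i$. Let $P,S\subseteq A_i$ be disjoint, with $|P|+|S|\le M$.*

*(a) If $P\cup S$ is proper, then $\Pr[P\subseteq F_i,\ S\subseteq A_{i+1}^*]\le r_i^{|P|}(a_{i+1}/a_i)^{|S|}$.*

*(b) If all pairs of $S$ occupy one slot, then $\Pr[S\subseteq A^*_{i+1}]\le\big(\exp(\gamma h_i)\,a_{i+1}/a_i\big)^{|S|}$.*

*(c) Any $k$ given live edges all remain live with probability at most $(1-\beta\gamma)^k$.*

*Proof.* Reveal the firings in the edge order. Call a live edge *idle* if it fires nothing, or if it fires a spoiled pair and has at most $\ell_i-\ell_{i+1}$ spoiled pairs. By Steps 2–4, every edge carrying a pair of $A^*_{i+1}$ is idle.

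The spoiled pairs on an edge are determined by earlier firings. Given those firings, (N2) shows that the edge is idle with probability at most
$$1-\gamma+7\gamma^2/\varepsilon\le\exp(-\gamma+\eta\gamma/2)\le1-\beta\gamma .$$
This proves (c).

For (a), let $Y$ be the set of pairs in $\bigcup_{x\in S}N(x)$ that do not lie on edges of $P\cup S$. By (O1), (O2) and inclusion–exclusion,
$$|Y|\ge\sum_{x\in S}\big(|N(x)|-8M^2\big).\tag{3}$$
The event in (a) requires all of the following:

* each edge of $P$ fires its prescribed pair;
* each edge of $S$ is idle;
* no other edge fires a pair of $Y$;
* all coins of $S$ show tails.

An edge carrying $k$ pairs of $Y$ avoids them with probability $1-r_ik\le\exp(-r_ik)$. Multiplying the conditional probabilities gives the bound
$$r_i^{|P|}\exp\Big(|S|(-\gamma+\eta\gamma/2)-r_i|Y|-\sum_{x\in S}(\kappa_i-r_i|N(x)|)\Big).$$
Since $8M^2r_i\le8\gamma K^{-5}\le\eta\gamma/2$, part (a) follows from (3).

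For (b), take $P=\emptyset$ and first remove from each $N(x)$ the at most $h_i\ell_i$ pairs in the common slot. Each summand in (3) drops by at most $h_i\ell_i$. This costs a factor $\exp(\gamma h_i)$ for each pair of $S$. ∎

A *witness* is a proper set of pairs, each labelled *plain* or *marked*. We use two notions of *occurrence at time $i$*, each with its own weights.

| | Plain pairs lie in | Marked pairs lie in | Plain weight $s$ | Marked weight |
|---|---|---|---|---|
| Type I ($i\le T$) | $\phi_i$ | $A_i^*$ | $s_i$ | $a_i$ |
| Type II ($i<T$) | $\psi_i$ | $\psi_i\setminus\phi_i$ | $1/((1+\varepsilon)\Delta)$ | $\gamma s$ |

Let $\operatorname{wt}(W)$ be the product of the weights of the pairs of $W$.

**Lemma 6 (witness lemma).** *For either type, a fixed witness $W$ with at most $M$ pairs occurs at time $i$ with probability at most $\operatorname{wt}(W)$.*

*Proof.* For Type I, prescribe for each plain pair $x$ the round $t(x)<i$ in which it is accepted. Let $P_j$ be the set of plain pairs with $t(x)=j$. Let $S_j$ consist of the marked pairs and the plain pairs with $t(x)>j$. For each $j<i$ we need $P_j\subseteq F_j$ and $S_j\subseteq A^*_{j+1}$, which is impossible unless $P_j\cup S_j\subseteq A_j$. Applying Lemma 5(a) in each round bounds the probability by
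$$\prod_{x\text{ marked}}a_i\prod_{x\text{ plain}}a_{t(x)}r_{t(x)}.$$
Now sum over the prescriptions, using $\sum_{j<i}a_jr_j\le s_i$ from (N3).

For Type II, prescribe which plain pairs lie in $\phi_i$. All other pairs of $W$ must lie in $A_i\subseteq A_i^*$ and fire in round $i$. They lie on distinct edges, so they fire independently. Apply the Type I bound and sum over the prescriptions. Each plain pair contributes $s_i+a_ir_i\le s$, and each marked pair contributes $a_ir_i\le\gamma s$, by (N3). ∎

## 5. Summing over witnesses

Fix a type and a time. Put $\rho=\Delta s<1$, and note that $qs\le2$.

A *piece* is a witness with at most $8L$ pairs, at most three colours and at most two marked pairs. A piece $Q$ *fits* a witness $W$ if $W\cup Q$ is proper. In that case we regard $W\cup Q$ as a witness in which the pairs of $W$ keep their labels. It occurs whenever both $W$ and $Q$ do. Its weight is $\operatorname{wt}(W)\operatorname{wt}(Q\setminus W)$, and we call the second factor the *cost* of $Q$.

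A witness is *small* if it is built from the empty witness by adding fewer than $m$ fitting pieces. A small witness has at most $3m$ colours and at most $2m$ marked pairs.

**Lemma 7.** *Let $\mu>0$. Suppose that for each small $W$ we have a deterministic indexed family $\mathcal Q(W)$ of pieces that fit $W$, of total cost at most $\mu$. Let $B$ be an event on which, for every small $W$ that occurs, at least $2\mu$ members of $\mathcal Q(W)$ occur. Then $\Pr[B]\le2^{-m}$.*

*Proof.* Consider sequences $Q_1,\dots,Q_m$ with $Q_j\in\mathcal Q(Q_1\cup\dots\cup Q_{j-1})$ for every $j$. The weights of their unions sum to at most $\mu^m$, and each union has at most $8Lm\le M$ pairs. By Lemma 6, the expected number of sequences whose union occurs is at most $\mu^m$. On $B$ there are at least $(2\mu)^m$ such sequences. Apply Markov's inequality. ∎

To bound total costs, we generate pieces one pair at a time and index them by the choices made. Only pieces that fit $W$ are counted. A pair is *new* if it is not in $W$ and was not generated earlier. We charge a new pair its weight, and any other pair 1. The cost of a piece is the product of these charges. The following rules bound the total charge over all options for the next pair.

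* **(T1)** If its colour and one end are given, and its weight is at most $s$, the total charge is at most 1. Indeed, if that slot is already occupied, properness allows only the occupying pair. Otherwise there are at most Δ options, each charged at most $s$.
* **(T2)** If it is known to be new, and its colour and one end are given, the total charge is at most Δ times its weight. If both ends are given, the factor Δ is dropped.
* **(T3)** We call certain colours *fresh*. A fresh colour is absent from $W$, and no pair of that colour is generated twice, so all its pairs are new. It may be left unspecified until its first pair is generated. We then choose the edge first and the colour from its list, at an extra factor of $q$.

## 6. Failures are rare

Put $\delta=\exp(-K^{7/2})$, so that $2^{-m}\le\delta/2$.

**Lemma 8.** *Fix $1\le i\le T$, a slot $z$, a pair $x=(e,c)$, a vertex $w\notin e$, and a pair $x'=(e',c')$ with $e'\ne e$. In the state $(\phi_i,A_i^*)$, each of the following has probability at most $\delta$:*

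1. *more than $h_i\ell_i$ available pairs occupy $z$;*
2. *$x$ is available and has more than $M$ rivals on edges containing $w$;*
3. *$x$ and $x'$ are available and have more than $M$ common rivals;*
4. *$x$ is available, satisfies (R2), and has more than $\theta_i\ell_i$ rivals.*

*Proof.* **Part 1.** Condition on the history before round $i-1$. At most $h_{i-1}\ell_{i-1}$ pairs of $A_{i-1}$ occupy $z$. By Lemma 5(b), (2) and (N4), the probability is at most
$$\Big(\frac{\exp(-\eta\gamma)}{1-m/(h_i\ell_i)}\Big)^m\le\exp(-\eta\gamma m/2)\le\delta.$$
Here we used $m/(h_i\ell_i)=O(K^{-10})=o(\eta\gamma)$.

For the other parts we apply Lemma 7 with Type I. Given a small $W$, a colour is fresh if it is absent from $W$ and differs from $c$, and in Part 3 also from $c'$.

**Part 2.** The pieces are plain paths from an end of $e$ to $w$, with fewer than $2L$ edges, coloured $d,c,d,\dots$ with $d$ fresh.

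Choose the end of $e$ and the length, and generate the path backwards from $w$. The last pair generated has colour $d$ and both ends given. By (T1)–(T3), the total cost is at most $2\cdot2L\cdot qs\le8L=:\mu$.

On the event in question, Lemma 4 gives at least $M-3m\ge2\mu$ rivals at $w$ with distinct fresh second colours. Their arms ending at $w$ are occurring pieces. They fit every occurring $W$, because available pairs are compatible with $\phi_i$.

**Part 3.** We use two kinds of plain pieces. Each constituent path has fewer than $2L$ edges. Fix an end $u$ of $e$ that is not in $e'$.

*First kind.* This is a path from $u$ to an end $u'$ of $e'$, formed by joining two paths. One starts at $u$ and is coloured $d,c,d,\dots$. The other starts at $u'$ and is coloured $d,c',d,\dots$. The colour $d$ is fresh, and one of the two paths may be trivial.

Since $u\ne u'$, the first or last edge has colour $d$. Choose $u'$ and the two lengths, and generate the path from the opposite end, finishing with that edge. The total cost is at most $2(2L)^2qs\le16L^2$.

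*Second kind (used only when $c=c'$).* This consists of four paths. Two disjoint paths start at the ends of $e$ and are coloured $d,c,\dots,d$. Two disjoint paths start at the ends of $e'$, are coloured $d',c,\dots,d'$, and finish at the far ends of the first two. The colours $d\ne d'$ are fresh.

Choose the four lengths and the matching of the ends. The first two paths contribute at most $q$. Each of the other two finishes with a new pair having both ends given, so together they contribute at most $qs^2$. Pairs of colour $c$ may repeat, which (T1) allows. The total cost is at most $2(2L)^4q^2s^2\le128L^4$.

Take $\mu=144L^4$. Suppose that the event holds and that $W$ occurs. Each common rival $y$ has second colours $d$ and $d'$ with respect to $x$ and $x'$. By Lemma 4, both are fresh for at least $M-2(3m+2)\ge2\mu$ common rivals. Consider one of these.

If $d=d'$, take the arm for $x$ that starts at $u$, and the arm for $x'$ that finishes at the same end of $y$. Cut both at the first vertex of the former that lies on the latter. This gives a piece of the first kind.

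If $d\ne d'$, the colour of $y$ lies in $\{c,d\}\cap\{c',d'\}$, so it equals both $c$ and $c'$. The four arms then form a piece of the second kind.

These pieces occur, fit $W$, and have distinct values of $d$.

**Part 4.** Write $e=uv$. The pieces are paths from $u$ to $v$ with fewer than $4L$ edges, coloured $d,c,\dots,d$ with $d$ fresh. Each has exactly one marked pair, which is not in $W$.

Suppose that $j$ pairs precede the marked pair and $k$ follow it. Generate the former from $u$, the latter from $v$, and then the marked pair. Each plain pair of colour $d$ contributes at most $\rho$, and each plain pair of colour $c$ at most 1. The marked pair contributes at most $a_i$, and the choice of $d$ contributes $q$. Since $1-\rho=(p_i+\varepsilon)/(1+\varepsilon)$, (N3) bounds the total cost by
$$qa_i\Big(\sum_{j\ge0}\rho^{\lceil j/2\rceil}\Big)^2\le\frac{4qa_i}{(1-\rho)^2}\le\frac{5p_i\ell_i}{(p_i+\varepsilon)^2}=\frac{\theta_i\ell_i}{4}=:\mu .$$

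Suppose that the event holds and that $W$ occurs. At most $3m$ rivals of $x$ have a second colour that is not fresh. By (R2) and Lemma 4, at most $6mM$ rivals share an edge or a slot with a marked pair of $W$. We discard these $O(K^{13})$ rivals. As $\theta_i\ell_i\ge K^{16}/4$, at least $2\mu$ remain. Each of them, marked and taken with its arms, is an occurring piece that fits $W$. ∎

**Lemma 9.** *A given edge $e=uv$ fails in Step 4 of a given round $i$ with probability at most $\delta$.*

*Proof.* Let $U$ be the number of heads among the coins of $A_i(e)$, plus
$$\sum_{y\in F_i}|N(y)\cap A_i(e)|.$$
Let $Z$ count the pairs $x\in A_i(e)$ that are blocked by $\psi_i$ and satisfy $N(x)\cap F_i=\emptyset$. If $e$ stays uncoloured, it loses at most $U+Z$ pairs in Step 3. Put $t=\eta\gamma\ell_i/4\ge\eta K^{17}/4$. By (N2), failure requires $U>\kappa_i\ell_i+t$ or $Z>t$.

Condition on a history in which $e$ is live. Then $U$ is a sum of independent variables, one for each live edge and one for each coin. By (O1), they take values in $[0,M+1]$. By the symmetry of $N$ and the choice of the coins, $\mathbb EU=\kappa_i\ell_i$. So (1) gives
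$$\Pr[U>\kappa_i\ell_i+t]\le\exp\big(-\Omega(\eta^2\varepsilon\gamma\ell_i/M)\big)\le\exp(-K^9)\le\delta/2.$$

To bound $Z$, drop the conditioning and apply Lemma 7 with Type II. Now a colour is fresh if it is absent from $W$. The pieces are paths coloured $d,c,d,\dots$, where $c$ is a fresh colour in the list of $e$ and $d\neq c$ is arbitrary. There are two kinds.

*First kind.* This is a plain path with $L-1$ edges starting at $u$ or $v$. There are at most $q$ choices of $c$. The colour $d$ contributes a factor $q$ if it is fresh, and has at most $3m$ choices otherwise. At least $(L-2)/2$ pairs have colour $c$, and each contributes at most $\rho=1/(1+\varepsilon)$. As $\varepsilon L\ge500\ln\Delta$, the total cost is at most
$$2q(q+3m)(1+\varepsilon)^{-(L-2)/2}=o(1).$$

*Second kind.* This is a path from $u$ to $v$ of odd length $j$, where $3\le j<L$, with exactly two marked pairs. There are at most $qL^3$ choices of $c$, $j$ and the marked positions. Generate the first pair from $u$, then pairs $j,j-1,\dots,3$ from $v$, and finally the second pair. That pair has colour $c$, so it is new, and both its ends are given.

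If $d$ is fresh, all pairs are new and the contribution is at most $q\Delta^{j-1}s^j\gamma^2\le2\gamma^2$. The colours $d$ used in $W$ contribute at most $3ms$ altogether.

The total cost of both kinds is therefore at most
$$o(1)+qL^3(2\gamma^2+3ms)\le5L^3K^{16}=:\mu.$$

Let $x=(e,c)$ be counted by $Z$, with $c$ fresh. If a path blocks $x$, deleting $x$ from it gives an occurring piece of the first kind. Otherwise a cycle blocks $x$. Apart from $x$, this cycle has a pair in $\psi_i\setminus\phi_i$, since $\phi_i$ does not block $x$. If it had only one such pair, that pair would be a fired rival of $x$, contrary to $N(x)\cap F_i=\emptyset$. So it has at least two, and we obtain an occurring piece of the second kind.

These pieces fit every occurring $W$, because $\psi_i$ is proper. If $Z>t$, there are at least $t-3m\ge2\mu$ of them. Hence $\Pr[Z>t]\le2^{-m}\le\delta/2$. ∎

## 7. Proof of Theorem 1

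### Resampling the table

Put $\Delta'=3K^{17}$. For an edge $e$, let $B_e$ be the event that $e$ fails in some round, or that an end of $e$ meets more than $\Delta'$ live edges in $(\phi_T,A_T)$.

By Lemma 5(c), any $m$ given edges are all live at time $T$ with probability at most $p_T^m$. Since $\Delta p_T\le K^{17}$, inequality (2) shows that a given vertex meets more than $\Delta'$ live edges with probability at most $2^{-m}$.

Rivals lie within distance $O(L)$ of each other. So only $\Delta^{O(L)}$ choices of $z,x,w,x'$ in Lemma 8 are relevant to a failure of $e$ in Step 5. Lemmas 8 and 9 give
$$\Pr[B_e]\le T\Delta^{O(L)}\delta\le\exp(-K^3).$$

In each step of a round, the outcome at an edge is determined by the current data and the table entries within distance $O(L)$ of it. Hence $B_e$ depends only on the columns of edges within distance $O(LT)$ of $e$. It therefore shares a column with at most
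$$D=\Delta^{O(LT)}=\exp\big(O(K^2\ln^4\Delta)\big)$$
other events $B_f$.

Apply Theorem 2 with the columns as variables and $\lambda\equiv1/(D+1)$. Its hypothesis holds because
$$\lambda(1-\lambda)^D\ge\frac1{3(D+1)}\ge\exp(-K^3).$$
After at most $|E(G)|$ resamplings in expectation, we have a table for which no $B_e$ holds.

Fix the resulting state $(\phi,A)=(\phi_T,A_T)$, and put $\ell=\ell_T$. Every uncoloured edge has exactly $\ell$ available pairs, all of them $T$-regular. Every vertex meets at most $\Delta'$ uncoloured edges. Moreover,
$$\Delta/\ell\le K,\qquad\Delta'/\ell\le3K^{-2},\qquad2h_T+\theta_T=o(1).$$

### Completing the colouring

Let each uncoloured edge choose one of its available pairs, uniformly and independently. A *conflict* is a set $J$ of available pairs on distinct edges, of one of the following forms:

* **(C1)** $J=\{x,y\}$ with $y\in N(x)$;
* **(C2)** $3\le|J|\le12$, and $J$ forms an alternating cycle with some pairs of $\phi$;
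* **(C3)** $|J|=12$, and $J$ forms an alternating path with some pairs of $\phi$.

All pairs of $J$ are chosen with probability $\ell^{-|J|}$.

Fix an available pair $x=(uv,c)$. It lies in at most $(2h_T+\theta_T)\ell=o(\ell)$ conflicts of form (C1).

To count the others, walk from $x$ along the cycle or path, and let $d$ be its other colour. As in Lemma 4, the part between consecutive members of $J$ is a whole component, possibly trivial, of the subgraph that $\phi$ colours with $c$ and $d$. So, given $d$ and the walk so far, the starting vertex and the colour of the next member of $J$ are determined. This leaves at most $\Delta'$ options for that member.

The colour $d$ is that of the first pair after $x$. If this pair is in $\phi$, there are at most Δ options for $d$. Otherwise there are at most $\ell$ options once its edge is chosen. Thus $d$ contributes a factor of at most $3\Delta$.

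In a cycle, the last member of $J$ is determined, since it must join the walk to the far end of the component at the other end of $x$. Hence $x$ lies in at most $3\Delta(\Delta')^{j-2}$ conflicts of form (C2) and size $j$. In a path, $x$ has 12 possible positions among the members of $J$. Hence it lies in at most $36\Delta(\Delta')^{11}$ conflicts of form (C3).

Put $\lambda(J)=(2/\ell)^{|J|}$. The sum of $\lambda(J)$ over the conflicts that use a given edge is at most
$$\ell\Big[o(\ell)\Big(\frac2\ell\Big)^2+\sum_{j=3}^{12}3\Delta(\Delta')^{j-2}\Big(\frac2\ell\Big)^j+36\Delta(\Delta')^{11}\Big(\frac2\ell\Big)^{12}\Big].$$
The three terms are $o(1)$, $O(K^{-1})$ and $O(K^{-2})$, so the sum is at most $1/2$. Therefore
$$\lambda(J)\prod_{J'\sim J}(1-\lambda(J'))\ge(2/\ell)^{|J|}\,2^{-|J|}=\ell^{-|J|}.$$
By Theorem 2, after $O(|E(G)|)$ resamplings in expectation, the chosen pairs contain no conflict.

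Add the chosen pairs to $\phi$. The resulting colouring is proper by (C1). Consider an alternating cycle in it.

* It cannot have at most one chosen pair, because $(\phi,A)$ is a state.
* It cannot have between 2 and 12 chosen pairs, by (C1) and (C2).
* It cannot have more than 12, since it would then contain a path with exactly 12, contrary to (C3).

So the colouring is acyclic. By (C3), an alternating path has at most 11 chosen pairs. They divide it into at most 12 paths of $\phi$, each with fewer than $2L$ edges. Its length is therefore less than $24L\le25\ln^2\Delta$.

Finally, rivals, blocked pairs and chosen conflicts can all be found by following two-coloured paths in a proper partial colouring. So running the process on a table, and finding an event to resample in either stage, takes a number of operations polynomial in $|E(G)|$ and Δ. Both stages use $O(|E(G)|)$ resamplings in expectation. This proves Theorem 1. ∎

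## References

1. N. Alon, C. McDiarmid, B. Reed. Acyclic coloring of graphs. *Random Structures & Algorithms* 2 (1991), 277–288.
2. N. Alon, B. Sudakov, A. Zaks. Acyclic edge colorings of graphs. *J. Graph Theory* 37 (2001), 157–167.
3. X. S. Cai, G. Perarnau, B. Reed, A. B. Watts. Acyclic edge colourings of graphs with large girth. *Random Structures & Algorithms* 50 (2017); arXiv:1411.3047.
4. M. Delcourt, L. Postle. Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings. arXiv:2204.08981.
5. L. Esperet, A. Parreau. Acyclic edge-coloring using entropy compression. *European J. Combin.* 34 (2013), 1019–1027.
6. P. M. S. Fialho, B. N. B. de Lima, A. Procacci. A new bound on the acyclic edge chromatic number. *Discrete Math.* 343 (2020), 112037.
7. J. Fiamčík. The acyclic chromatic class of a graph (in Russian). *Math. Slovaca* 28 (1978), 139–145.
8. I. Giotis, L. Kirousis, K. I. Psaromiligkos, D. M. Thilikos. Acyclic edge coloring through the Lovász Local Lemma. *Theoret. Comput. Sci.* 665 (2017), 40–50.
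9. S. Glock, F. Joos, J. Kim, M. Kühn, L. Lichev. Conflict-free hypergraph matchings. *J. London Math. Soc.* 109 (2024).
10. J. Kahn. Asymptotically good list-colorings. *J. Combin. Theory Ser. A* 73 (1996), 1–59.
11. L. Kirousis, J. Livieratos, A. Singh. An improvement on the bound for the acyclic chromatic index. arXiv:2602.14859 (2026).
12. M. Kwan, A. Sah, M. Sawhney, M. Simkin. High-girth Steiner triple systems. *Ann. of Math.* 200 (2024).
13. M. Molloy, B. Reed. Further algorithmic aspects of the local lemma. *Proc. 30th STOC* (1998), 524–529.
14. M. Molloy, B. Reed. *Graph Colouring and the Probabilistic Method.* Springer, 2002.
15. R. A. Moser, G. Tardos. A constructive proof of the general Lovász Local Lemma. *J. ACM* 57 (2010), Article 11.
16. S. Ndreca, A. Procacci, B. Scoppola. Improved bounds on coloring of graphs. *European J. Combin.* 33 (2012), 592–609.
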